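\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}

\title{Constructing finitely ramified semisimple pro-$p$ extensions of $\QQ$}
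\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Totally real $p$-adic Lie extensions, inverse Galois problem, non-commutative Iwasawa theory, pseudo-nullity}
\subjclass[2020]{11R32 (primary), 11R23, 11F80 (secondary)}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $\h$ a semisimple Lie algebra over $\Qp$. We prove that $\QQ$ has a finitely ramified Galois extension whose Galois group is a uniform pro-$p$ group with Lie algebra $\h$ if and only if $\h$ has no anisotropic simple factor. These extensions are totally real. Earlier constructions allow infinitely many primes to ramify or start from a non-trivial residual representation. We deduce that the failure of pseudo-nullity discovered by Hachimori and Sharifi occurs over $\QQ(\mu_p)$, with arbitrarily large rank, for each of the resulting Lie algebras $\h\oplus\Qp$.
\end{abstract}

\maketitle

\section{Introduction}

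\subsection{Setup and notation}
In all that follows, $p$ is an odd prime. We write $\cG$ for the Galois group of the maximal pro-$p$ extension of $\QQ$. If $S$ is a finite set of primes different from $p$, then $G_S$ is the quotient of $\cG$ that corresponds to the maximal pro-$p$ extension unramified outside $S\cup\{p\}$. An extension is \emph{finitely ramified} if it is unramified outside a finite set of primes. Note that every pro-$p$ extension of $\QQ$ is totally real.

A pro-$p$ group $H$ is \emph{uniform} if it is finitely generated, torsion-free and satisfies $[H,H]\subset H^p$ (see \cite[Theorem~4.5]{DDMS}). Such a group is a $p$-adic Lie group, and every finite-dimensional Lie algebra over $\Qp$ is the Lie algebra of a uniform group.

A simple Lie algebra $\g$ over $\Qp$ is \emph{isotropic} if it contains an element $e\ne0$ such that $\ad e$ is nilpotent, and \emph{anisotropic} otherwise. By a theorem of Kneser \cite{kneser}, the anisotropic ones are the algebras $\mathfrak{sl}_1(D)$, where $D$ is a non-commutative division algebra of finite dimension over $\Qp$. For example, $\mathfrak{sl}_n(D)$ is isotropic for $n\ge2$, and so is every quasi-split simple Lie algebra over a finite extension of $\Qp$. Semisimple Lie algebras are understood to be non-zero.

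If $H$ is a compact $p$-adic Lie group, $\Lambda(H)$ denotes its Iwasawa algebra over $\Zp$.

\subsection{Main results}
We are concerned with the following case of the inverse Galois problem: which $p$-adic Lie algebras come from finitely ramified pro-$p$ extensions of $\QQ$? Classical Iwasawa theory supplies solvable examples. To our knowledge, no non-solvable example was known, even with Lie algebra $\mathfrak{sl}_2(\Qp)$. Our first result settles the problem for uniform groups with semisimple Lie algebra.

\begin{thm}[Theorem~\ref{thm:main}]
Let $\h$ be a semisimple Lie algebra of dimension $d$ over $\Qp$. The following are equivalent.
\begin{enumerate}[(i)]
\item Every simple factor of $\h$ is isotropic.
\item There is a Galois extension $F/\QQ$ whose Galois group is uniform with Lie algebra $\h$.
\item There is such an extension in which at most $2d^4$ primes ramify.
\end{enumerate}
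\end{thm}

The closest earlier work is that of Hajir, Larsen, Maire and Ramakrishna \cite{HLMR}. They realize many pro-$p$ groups over $\QQ$, including congruence subgroups of $\mathrm{SL}_n(\Zp)$, by tamely ramified extensions in which infinitely many primes are allowed to ramify. They also point out the obstruction from tame inertia that gives (ii)$\Rightarrow$(i). The new assertion is (i)$\Rightarrow$(iii). We allow $p$ to ramify, which is unavoidable according to the Fontaine--Mazur conjecture.

In terms of Galois representations, we obtain the following.

\begin{thm}[Corollary~\ref{cor:reps}]
Let $\mathbf{H}$ be a semisimple algebraic group over $\Qp$ whose Lie algebra has no anisotropic factor. Every neighbourhood of $1$ in $\mathbf{H}(\Qp)$ contains an open subgroup that is the image of a finitely ramified continuous representation of $\Gal(\overline{\QQ}/\QQ)$.
\end{thm}

Finitely ramified representations with open image have been constructed by Greenberg \cite{greenberg} and Maire \cite{maire} from free pro-$p$ Galois groups over imaginary fields. In their examples, complex conjugation acts non-trivially on the Lie algebra. Ramakrishna \cite{ramakrishna} found an even representation onto $\mathrm{SL}_2(\ZZ_3)$ by deforming a given representation modulo $3$, and Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2} have proved lifting theorems for general reductive groups. These theorems require $p$ to be large and, as far as we know, do not produce lifts with open image of the trivial residual representation. The representations above are trivial modulo any prescribed power of $p$.

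Our second result belongs to non-commutative Iwasawa theory. Let $K_\infty$ be a finitely ramified $p$-adic Lie extension of a number field, of dimension at least two and containing the cyclotomic $\Zp$-extension. Let $\X$ be the Galois group of its maximal unramified abelian pro-$p$ extension. Hachimori and Sharifi \cite{HS} discovered that $\X$ need not be pseudo-null. Their method takes as input a totally real $p$-adic Lie extension together with the vanishing of a $\mu$-invariant. Our extensions supply both, because they are pro-$p$ over $\QQ$.

\begin{thm}[Corollary~\ref{cor:pseudonull}]
Let $\h$ be a semisimple Lie algebra over $\Qp$ with no anisotropic factor and let $r\ge1$. There is a finitely ramified Galois extension $K_\infty/\QQ(\mu_p)$ containing $\QQ(\mu_{p^\infty})$, whose Galois group is a torsion-free pro-$p$ Lie group with Lie algebra $\h\oplus\Qp$, such that $\X$ is not pseudo-null. More precisely, $\X$ has a direct summand that is finitely generated of rank at least $r$ over $\Lambda(\Gal(K_\infty/\QQ(\mu_{p^\infty})))$.
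\end{thm}

For $\h=\mathfrak{sl}_2(\Qp)$, this gives examples for every odd $p$ with Lie algebra $\mathfrak{gl}_2(\Qp)$, which is also that of the division tower of an elliptic curve without complex multiplication.

We now describe the proof. For a set $S$ of $s$ primes congruent to $1$ modulo $p$, the group $G_S$ has $s+1$ generators and $s$ relations. The relations are not known exactly. However, if the primes are congruent to $1$ modulo a high power of $p$, the leading terms of the relations near the trivial representation are quadratic equations in the Lie algebra, and Chebotarev's theorem lets us prescribe their coefficients. We choose these so that the equations have a solution at which the Jacobian is surjective, and we conclude by Hensel's lemma. The main difficulty is that some entries of the Jacobian cannot be prescribed.

The passage from Koch's relations to a Lie algebra defined by linking numbers is due to Labute \cite{labute}, who used it to rule out tamely ramified representations. The idea of shrinking a tangent space with auxiliary primes is Ramakrishna's \cite{ramakrishna2}, and that of doing so modulo a high power of $p$ is central to \cite{FKP1}. Our proof does not rely on the results of these papers.

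We point out two limitations. We prescribe the Galois group only up to commensurability, and we do not decide whether anisotropic Lie algebras occur for totally real extensions of larger base fields.

\section{Preliminary results}

\subsection{Generators and relations for $G_S$}\label{S:koch}
Let $\chi:\cG\to1+p\Zp$ be the pro-$p$ part of the cyclotomic character. We fix an element $\gamma$ of an inertia group at $p$ such that $\chi(\gamma)=\exp(p)$.

Let $S=\{\ell_1,\ldots,\ell_s\}$ be a possibly empty set of primes congruent to $1$ modulo $p$. For each $i$, choose a place above $\ell_i$, a generator $\tau_i\in\cG$ of its inertia group and a Frobenius lift $\sigma_i\in\cG$. Thus $\sigma_i\tau_i\sigma_i^{-1}=\tau_i^{\ell_i}$. Let $\cF$ be the free pro-$p$ group on $x_0,\ldots,x_s$, and map it to $G_S$ by $x_0\mapsto\gamma$ and $x_i\mapsto\tau_i$. We shall use the following theorem of Koch \cite[\S11.4]{koch}.

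\begin{theorem}\label{thm:koch}
The map $\cF\to G_S$ is surjective. If $y_i\in\cF$ is any element mapping to the image of $\sigma_i$, then the kernel is the closed normal subgroup generated by the elements $y_ix_iy_i^{-1}x_i^{-\ell_i}$, $1\le i\le s$.
\end{theorem}

Let $N$ be the closed normal subgroup of $\cF$ generated by $x_1,\ldots,x_s$. Then $\cF=N\rtimes x_0^{\Zp}$, and $N^{\mathrm{ab}}$ is the free $\Zp[[T]]$-module on $x_1,\ldots,x_s$, where $1+T$ acts as conjugation by $x_0$. Since $\chi(\sigma_i)=\ell_i$ and $\chi(\tau_j)=1$, we have
\begin{equation}\label{eq:yi}
y_i=w_i\,x_0^{(\log\ell_i)/p}
\end{equation}
for some $w_i\in N$, where $\log$ is the $p$-adic logarithm. We write the image of $w_i$ in $N^{\mathrm{ab}}$ as
\[
\sum_{j=1}^sA_{ij}(T)\,x_j,\qquad A_{ij}(T)=a_{ij}+b_{ij}T+\cdots.
\]

A \emph{marked set of level $m\ge1$} is a set $S$ of primes congruent to $1$ modulo $p^m$, together with a choice of the elements $\tau_i$, $\sigma_i$ and $y_i$. Its \emph{invariants} are the $p$-adic integers
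\[
c_i=p^{-m}\log\ell_i,\qquad a_{ij},\qquad b_{ij}\qquad(1\le i,j\le s).
\]

\subsection{Prescribing the invariants}

\begin{lemma}\label{lem:cheb}
Let $S$ be a marked set of level $m$ with $s$ elements, and let $c$, $\alpha_1,\ldots,\alpha_{s+1}$ and $\beta_1,\ldots,\beta_s$ be elements of $\Zp$. There is a marked set $S'=S\cup\{\ell_{s+1}\}$ of level $m$ with $s+1$ elements, whose invariants with indices $i,j\le s$ are those of $S$, such that
\[
c_{s+1}\equiv c,\quad a_{s+1,s+1}\equiv\alpha_{s+1},\quad a_{s+1,j}\equiv\alpha_j,\quad b_{s+1,j}\equiv0,\quad a_{j,s+1}\equiv\beta_j\pmod{p^m}
\]
for all $j\le s$.
\end{lemma}
\begin{proof}
Let $\Omega\subset\cF$ be the set of the elements $wx_0^n$ such that $n\equiv p^{m-1}c$ modulo $p^{2m-1}$ and the image of $w\in N$ in $N^{\mathrm{ab}}$ is congruent to $\sum_{j\le s}\alpha_jx_j$ modulo $(p^m,T^2)$. It is open and non-empty, hence so is its image in $G_S$. We may therefore find a finite Galois $p$-extension $M/\QQ$, unramified outside $S\cup\{p\}$, and an element $g_1\in\Gal(M/\QQ)$ all of whose preimages in $G_S$ lift to $\Omega$. As $\chi(\Omega)\subset1+p^m\Zp$, the element $g_1$ is trivial on $M\cap\QQ(\mu_{p^m})$.

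Let $M'=\QQ(\mu_{p^m},\ell_1^{1/p^m},\ldots,\ell_s^{1/p^m})$. Kummer theory identifies the group $\Gal(M'/\QQ(\mu_{p^m}))$ with $\mu_{p^m}^s$. Fix a generator $\zeta$ of $\mu_{p^m}$ and let $g_2=(\zeta^{\beta_j})_j$. Complex conjugation acts on $\mu_{p^m}^s$ by inversion, so this subgroup dies in every $p$-quotient of $\Gal(M'/\QQ)$. It follows that $M\cap M'\subset\QQ(\mu_{p^m})$, and that $g_1$ and $g_2$ are the restrictions of an element $g\in\Gal(MM'/\QQ)$.

By Chebotarev's theorem, there exist a prime $\ell=\ell_{s+1}\notin S\cup\{p\}$ and a place $\mathfrak{l}$ of $\overline{\QQ}$ above it whose Frobenius is $g$. We have
\[
\ell\equiv1\pmod{p^m},\qquad\ell_j^{(\ell-1)/p^m}\equiv\zeta^{\beta_j}\pmod{\mathfrak{l}}.
\]
Let $\psi:\cG\to\mu_{p^m}(\mathbb{F}_\ell)$ be the $(\ell-1)/p^m$-th power of the mod $\ell$ cyclotomic character. It maps the inertia group of $\mathfrak{l}$ onto $\mu_{p^m}(\mathbb{F}_\ell)$, so we may choose the generator $\tau_{s+1}$ such that $\psi(\tau_{s+1})\equiv\zeta$. Choose a Frobenius lift $\sigma_{s+1}$ at $\mathfrak{l}$.

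The kernel of $G_{S'}\to G_S$ is the closed normal subgroup generated by $\tau_{s+1}$. Hence, for $j\le s$, we obtain a lift of $\sigma_j\in G_{S'}$ on multiplying the old $y_j$ on the left by an element of the closed normal subgroup generated by $x_{s+1}$. This does not affect $A_{ji}$ for $i\le s$. In the same way, we may take $y_{s+1}$ to be an element of $\Omega$ corrected by an element of this normal subgroup. This gives the congruences for $c_{s+1}$, $a_{s+1,j}$ and $b_{s+1,j}$.

The character $\psi$ kills $\gamma,\tau_1,\ldots,\tau_s$. For $j\le s$, we deduce that
\[
\zeta^{a_{j,s+1}}\equiv\psi(\sigma_j)\equiv\ell_j^{(\ell-1)/p^m}\equiv\zeta^{\beta_j}\pmod{\mathfrak{l}},
\]
so $a_{j,s+1}\equiv\beta_j$ modulo $p^m$. Finally, replacing $(\sigma_{s+1},y_{s+1})$ by $(\tau_{s+1}^n\sigma_{s+1},x_{s+1}^ny_{s+1})$ adds $n$ to $a_{s+1,s+1}$ and leaves the other invariants unchanged.
\end{proof}

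Consider a tuple $(c,a,b)$, where $c\in\Zp^s$ and $a,b$ are $s\times s$ matrices over $\Zp$. We call it \emph{realizable} if, for all $m$ in some infinite set of positive integers, there is a marked set of level $m$ whose invariants $(c^{(m)},a^{(m)},b^{(m)})$ satisfy
\[
c^{(m)}\equiv c\pmod{p^m},\qquad a^{(m)}\equiv a\pmod{p^m},\qquad\lim_mb^{(m)}=b.
\]
The empty tuple is realizable.

\begin{corollary}\label{cor:extend}
Let $(c,a,b)$ be a realizable tuple of size $s\ge0$. Extend $c$ and $a$ in any way to a vector and a matrix of size $s'>s$ over $\Zp$. Then $b$ has an extension for which the new tuple is realizable and $b_{ij}=0$ whenever $j\le s<i$.
\end{corollary}
\begin{proof}
For each $m$, apply Lemma~\ref{lem:cheb} $s'-s$ times. Since $\Zp$ is compact, the resulting matrices $b^{(m)}$ converge along a subsequence.
\end{proof}

We make no claim about the entries $b_{ij}$ with $j>s$, except that they lie in $\Zp$.

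\section{From linking systems to Galois representations}\label{S:hensel}

In \S\S\ref{S:hensel}--\ref{S:jacobian}, we fix an isotropic simple Lie algebra $\g$ of dimension $d$ over $\Qp$ and a $\Zp$-lattice $L\subset\g$ with $[L,L]\subset L$. Let $E$ be the centroid of $\g$. It is a finite extension of $\Qp$ over which $\g$ is absolutely simple. For $k\ge1$, let $U_k$ be the set $p^kL$ with the group law given by the Baker--Campbell--Hausdorff series. This is a uniform group with Lie algebra $\g$ (see \cite[Theorem~9.8]{DDMS}).

By a \emph{triple} we mean non-zero elements $(e,h,f)$ of $\g$ such that $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$.

\subsection{Linking systems}
A \emph{linking system} of size $s$ consists of a realizable tuple $(c,a,b)$ of size $s$, with all $c_i\ne0$, and elements $\xi_1,\ldots,\xi_s\in L$. Writing $\eta_i=\sum_ja_{ij}\xi_j$, we require the following.
\begin{enumerate}
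\item[(L1)] For each $i$, there is a triple $(e,h,f)$ with $e=\xi_i$ and $h=2\eta_i/c_i$.
\item[(L2)] The elements $\eta_i\wedge\xi_i$ span $\bigwedge^2_{\Qp}\g$.
\end{enumerate}
In particular, $[\eta_i,\xi_i]=c_i\xi_i$. On applying the Lie bracket to (L2), we see that the $\xi_i$ span $\g$ over $\Qp$.

The \emph{Jacobian} of the system is the $E$-linear map $J:\g^{s+1}\to\g^s$ whose components are
\begin{equation}\label{eq:J}
J_i(\delta,u_1,\ldots,u_s)=\Big[c_i\delta+\sum_j\big(a_{ij}u_j+p\,b_{ij}[\delta,\xi_j]\big),\ \xi_i\Big]+[\eta_i,u_i]-c_iu_i.
\end{equation}
By the Jacobi identity, $\ker J$ contains the vectors $(0,[x,\xi_1],\ldots,[x,\xi_s])$ for $x\in\g$. We call these \emph{inner}. They form a space isomorphic to $\g$, so $J$ is surjective if and only if every element of $\ker J$ is inner.

\subsection{Lifting an approximate solution}

\begin{prop}\label{prop:hensel}
Suppose that there is a linking system of size $s$ with surjective Jacobian. Then there is an integer $k\ge0$ with the following property. For infinitely many $m$, there exist a marked set $S$ of level $m$ with $s$ elements and a continuous homomorphism $\rho:G_S\to U_{m-k}$ such that the closed subgroup generated by $\rho(\tau_1),\ldots,\rho(\tau_s)$ contains $U_{m+k}$.
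\end{prop}
\begin{proof}
Choose $k$ such that
\[
J(L^{s+1})\supset p^kL^s\qquad\text{and}\qquad\sum_i\Zp\xi_i\supset p^kL.
\]
Let $m>2k$ be such that there is a marked set $S$ of level $m$ whose invariants satisfy $c^{(m)}\equiv c$, $a^{(m)}\equiv a$ modulo $p^m$ and $b^{(m)}\equiv b$ modulo $p^{k+1}$. There are infinitely many such $m$.

Let $R$ be the $p$-adic completion of the ring of polynomial functions over $\Zp$ on $L^{s+1}$. Put $L_R=L\otimes R$ and let $(\delta,X_1,\ldots,X_s)\in L_R^{s+1}$ be the universal point. The coefficients in degree $n$ of the Baker--Campbell--Hausdorff series have valuation at least $-\lfloor(n-1)/(p-1)\rfloor$. Hence this series defines a group law $*$ on $\cU_1=pL_R$. Conjugation by $u$ is $\exp(\ad u)$, the $n$-th power of $u$ is $nu$, and the sets $\cU_j=p^jL_R$ are normal subgroups whose cosets are the additive cosets. Since $p$ is odd, we have
\begin{equation}\label{eq:BCH}
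u*v\equiv u+v,\qquad\exp(\ad u)\equiv1+\ad u\pmod{p^{2j}}
\end{equation}
for $u,v\in\cU_j$.

The groups $\cU_1/\cU_j$ are nilpotent of $p$-power exponent, so their finitely generated subgroups are finite $p$-groups. There is therefore a continuous homomorphism
\[
\tilde\rho:\cF\to\cU_1,\qquad x_0\mapsto p\delta,\qquad x_i\mapsto p^mX_i.
\]
It maps $N$ into $\cU_m$. By \eqref{eq:BCH}, it induces a map of $\Zp[[T]]$-modules $N^{\mathrm{ab}}\to p^mL_R/p^{2m}L_R$, where $1+T$ acts on the target as $\exp(p\ad\delta)$. It now follows from \eqref{eq:yi} that
\[
\tilde\rho(y_i)\equiv p^mY_i\pmod{p^{2m}},\qquad Y_i=c_i\delta+\sum_jA_{ij}\big(\exp(p\ad\delta)-1\big)X_j.
\]

Define
\[
\Phi_i=p^{-m}\big(\exp(\ad\tilde\rho(y_i))X_i-\ell_iX_i\big).
\]
Since $\ell_i\equiv1+p^mc_i$ modulo $p^{2m}$, the congruence \eqref{eq:BCH} shows that $\Phi_i\in L_R$ and
\begin{equation}\label{eq:Phi}
\Phi_i\equiv[Y_i,X_i]-c_iX_i\pmod{p^mL_R}.
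\end{equation}
Thus $\Phi=(\Phi_i)_i$ is a map $L^{s+1}\to L^s$ given by restricted power series over $\Zp$. By Theorem~\ref{thm:koch}, the specialization of $\tilde\rho$ at a point $z\in L^{s+1}$ factors through $G_S$ if and only if $\Phi(z)=0$.

Let $z_0=(0,\xi_1,\ldots,\xi_s)$. By \eqref{eq:Phi}, we have $\Phi(z_0)\equiv0$ modulo $p^m$. Up to terms of degree at least two in $\delta$, the operator $A_{ij}(\exp(p\ad\delta)-1)$ equals $a_{ij}^{(m)}+p\,b_{ij}^{(m)}\ad\delta$. Comparing \eqref{eq:Phi} with \eqref{eq:J}, we see that the derivative of $\Phi$ at $z_0$ is congruent to $J$ modulo $p^{k+1}$. By Nakayama's lemma, its image contains $p^kL^s$. As $m>2k$, Hensel's lemma gives a zero $z=(\delta',\xi_1',\ldots,\xi_s')$ of $\Phi$ with $z\equiv z_0$ modulo $p^{m-k}$.

Let $\rho$ be the corresponding representation of $G_S$. It takes values in $U_{m-k}$, and $\rho(\tau_i)=p^m\xi_i'$. Since $m-k>k$, the $\Zp$-span of the $\xi_i'$ still contains $p^kL$. Let $j\ge m+k$ and $v\in L$, and write $p^kv=\sum_in_i\xi_i'$ with $n_i\in\Zp$. By \eqref{eq:BCH},
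\[
\prod_i\rho(\tau_i)^{p^{j-m-k}n_i}\equiv p^jv\pmod{p^{2(j-k)}},
\]
and $2(j-k)>j$. Hence the closed subgroup generated by the $\rho(\tau_i)$ meets every coset of $U_{j+1}$ in $U_j$, for all $j\ge m+k$. It therefore contains $U_{m+k}$.
\end{proof}

\section{Interlude: $\mathfrak{sl}_2$-triples}\label{S:triples}

By the Jacobson--Morozov theorem, every non-zero nilpotent element of $\g$ is the first member of a triple. In particular, triples exist. The group $\Aut_E(\g)$ permutes them, and it contains $\exp(\ad x)$ for all sufficiently small $x\in\g$. Hence a subspace of $\g$, $\End_E(\g)$ or $\bigwedge^2_{\Qp}\g$ that is stable under $\Aut_E(\g)$ is a $\g$-submodule.

Let $\Delta=(e,h,f)$ be a triple. We write $\g=\bigoplus_n\g_n(\Delta)$ for the eigenspace decomposition of $\ad h$. We have $[\g_0(\Delta),e]=\g_2(\Delta)$. Let
\[
\varphi_\Delta:\g\longrightarrow\g_2(\Delta)
\]
be the map sending $x$ to the component of weight $2$ of $[x,e]$. The \emph{partner} of $\Delta$ is the triple $\Delta'=\exp(\ad f)\Delta$, whose third member is again $f$.

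\begin{lemma}\label{lem:partner}
The restriction of $\varphi_\Delta$ to $\g_2(\Delta')$ and the restriction of $\varphi_{\Delta'}$ to $\g_2(\Delta)$ are both bijective.
\end{lemma}
\begin{proof}
We have $\g_2(\Delta')=\exp(\ad f)\g_2(\Delta)$. If $v\in\g_2(\Delta)$, the component of weight $0$ of $\exp(\ad f)v$ is $[f,v]$. Hence
\[
\varphi_\Delta(\exp(\ad f)v)=-(\ad e)(\ad f)v.
\]
The operator $ef$ is invertible on the weight $2$ subspace of any finite-dimensional representation of $\mathfrak{sl}_2$. This proves the first assertion. The second follows in the same way from $\Delta=\exp(-\ad f)\Delta'$.
\end{proof}

We may thus define $P_\Delta\in\End_E(\g)$ to be the projection onto $\g_2(\Delta')$ along $\ker\varphi_\Delta$. It is not a scalar.

\begin{lemma}\label{lem:algebra}
The projections $P_\Delta$ generate $\End_E(\g)$ as a unital $E$-algebra.
\end{lemma}
\begin{proof}
Let $\cA$ be the algebra that they generate. It is stable under $\Aut_E(\g)$, so $[\ad x,\cA]\subset\cA$ for all $x\in\g$. We extend scalars from $E$ to an algebraic closure and keep the same notation.

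In characteristic zero, derivations preserve the radical $\mathfrak{r}$ of $\cA$. Hence $\mathfrak{r}\g$ is a proper ideal of $\g$, which forces $\mathfrak{r}=0$. Derivations kill central idempotents, so those of $\cA$ commute with $\ad\g$. By Schur's lemma, $\cA$ is simple. We may therefore write $\g=V\otimes V'$ with $\cA=\End(V)\otimes1$, and $\dim V>1$.

All derivations of $\End(V)$ are inner. Consequently, there is a unique decomposition $\ad x=\pi(x)\otimes1+1\otimes\pi'(x)$ in which $\pi(x)$ has trace zero. The maps $\pi$ and $\pi'$ are irreducible representations of $\g$. Suppose that $\dim V'>1$. Then their highest weights $\lambda$ and $\lambda'$ are both non-zero, so $(\lambda,\lambda')\ne0$ because $\g$ is simple. Let $(x_i)$ and $(x^i)$ be dual bases for the Killing form. The operator $\sum_i\pi(x_i)\otimes\pi'(x^i)$ commutes with $\ad\g$, has trace zero, and has the eigenvalue $(\lambda,\lambda')$ on the product of the highest weight vectors. This contradicts Schur's lemma. Hence $\dim V'=1$.
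\end{proof}

\begin{lemma}\label{lem:wedge}
As $(e,h,f)$ runs through all triples, the elements $h\wedge e$ span $\bigwedge^2_{\Qp}\g$.
\end{lemma}
\begin{proof}
Their span $\Sigma$ is a $\g$-submodule. Its image under the Lie bracket is a non-zero ideal, hence all of $\g$. It remains to show that $\Sigma$ contains the kernel of the bracket.

Take any triple and a non-zero element $e$ in its eigenspace of highest weight. Then $(\ad e)^3=0$. Hence $e$ belongs to a triple $\Delta=(e,h,f)$ whose weights lie between $-2$ and $2$. We write $\g_n=\g_n(\Delta)$. Letting $\g_0$ act on $h\wedge e$, we find that $h\wedge\g_2\subset\Sigma$. If $v\in\g_2$ and $x\in\g_n$ with $n\in\{1,2\}$, then $x$ sends $h\wedge v$ to $-n\,x\wedge v$. Therefore,
\begin{equation}\label{eq:top}
(\g_1\oplus\g_2)\wedge\g_2\subset\Sigma.
\end{equation}

We now extend scalars from $\Qp$ to $\overline{\QQ}_p$. The algebra $\g$ becomes a sum of simple factors, one for each embedding of $E$, and $e$ has a non-zero component in each of them. Choose a Cartan subalgebra containing $h$ and positive roots for which $h$ is dominant. The highest root $\theta$ of each factor satisfies $\theta(h)=2$. By a theorem of Kostant \cite{kostant}, the kernel of the bracket on the exterior square of a simple factor is generated as a module by the vectors $e_\theta\wedge e_{\theta-\alpha}$, where $\alpha$ runs through the simple roots such that $\theta-\alpha$ is a root. The tensor product of two distinct factors is an irreducible module, generated by $e_\theta\wedge e_{\theta'}$. In view of \eqref{eq:top}, it suffices to show that $\alpha(h)\le1$ for every such $\alpha$.

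Suppose that $\alpha(h)=2$. Then $\alpha$ has coefficient $1$ in $\theta$, and the other simple roots of this factor vanish on $h$. Since $\langle\alpha,\theta^\vee\rangle=1$ and $\langle\theta,\theta^\vee\rangle=2$, there is a second simple root $\alpha'$ that is not orthogonal to $\theta$. The extended Dynkin diagram thus contains a cycle. The factor is then of type $A_n$ with $n\ge2$, and $\alpha$, $\alpha'$ are interchanged by $-w_0$, where $w_0$ is the longest element of the Weyl group. But $h$ is dominant and conjugate to $-h$, so it is fixed by $-w_0$. This gives $\alpha'(h)=2$, a contradiction.
\end{proof}

\section{Making the Jacobian surjective}\label{S:jacobian}

\subsection{The kernel and the cokernel of $J$}

\begin{lemma}\label{lem:start}
There is a linking system of size $d(d-1)/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:wedge}, there are triples $(e_i,h_i,f_i)$ such that the $h_i\wedge e_i$ form a basis of $\bigwedge^2_{\Qp}\g$. After rescaling $e_i$ and $f_i$, we may assume that $\xi_i=e_i$ lies in $L$. The $\xi_i$ span $\g$, so there exist a non-zero $q\in\Zp$ and $a_{ij}\in\Zp$ such that $qh_i=\sum_ja_{ij}\xi_j$. We put $c_i=2q$ and obtain $b$ by applying Corollary~\ref{cor:extend} to the empty tuple.
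\end{proof}

In the next two lemmas, we fix a linking system of size $s$ with Jacobian $J$.

\begin{lemma}\label{lem:kernel}
Let $(\delta,u_1,\ldots,u_s)$ be an element of $\ker J$ that is not inner. There exist a triple $\Delta=(e,h,f)$ and $\alpha_1,\ldots,\alpha_s\in\Qp$ such that
\[
\sum_j\alpha_j\xi_j=h\qquad\text{and}\qquad P_\Delta\Big(2\delta+\sum_j\alpha_ju_j\Big)\ne0.
\]
\end{lemma}
\begin{proof}
Suppose not. The intersection of the spaces $\ker\varphi_\Delta=\ker P_\Delta$ over all triples is a proper ideal of $\g$, so it is zero. On comparing two choices of $(\alpha_j)_j$ for each triple, we see that $\sum\alpha_j\xi_j=0$ implies $\sum\alpha_ju_j=0$. Hence there is a $\Qp$-linear map $D:\g\to\g$ with $D\xi_j=u_j$, and $2\delta+Dh\in\ker\varphi_\Delta$ for all $\Delta$.

A vector of weight $0$ is killed by $\ad e$ if and only if it is killed by $\ad f$. The triples $(e,h,f)$ and $(f,-h,e)$ therefore give the same space $\ker\varphi_\Delta$. This space contains both $2\delta+Dh$ and $2\delta-Dh$, hence $\delta$. As $\Delta$ is arbitrary, $\delta=0$.

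The equation $J_i=0$ now reads
\[
[D\eta_i,\xi_i]+[\eta_i,D\xi_i]-D[\eta_i,\xi_i]=0.
\]
By (L2), $D$ is a derivation of the semisimple $\Qp$-Lie algebra $\g$. Thus $D=\ad x$ for some $x$, and the given vector is inner. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:cokernel}
Let $\lambda=(\lambda_i)_i$ be a non-zero $E$-linear form on $\g^s$ such that $\lambda\circ J=0$. Then $\lambda_i\circ\ad\xi_i\ne0$ for some $i$.
\end{lemma}
\begin{proof}
Otherwise, \eqref{eq:J} shows that each $\lambda_i$ kills the images of both $\ad\xi_i$ and $\ad\eta_i-c_i$. For the triple in (L1), the first image contains the eigenspace of weight $2$ and the second contains all the other eigenspaces. Hence $\lambda=0$.
\end{proof}

\subsection{Auxiliary primes}
We now enlarge a linking system so as to shrink $\ker J$. The new elements $\xi_\nu$ will be very small. The entries of $b$ that we cannot prescribe always occur in \eqref{eq:J} multiplied by one of these elements, so they will be harmless.

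\begin{prop}\label{prop:shrink}
Suppose that the Jacobian $J$ of a linking system of size $s$ is not surjective. Then there is a linking system of size at most $s+4d$ whose Jacobian $J'$ satisfies $\dim_E\ker J'<\dim_E\ker J$.
\end{prop}
\begin{proof}
\emph{Step 1: a perturbation of $J$.}
Fix $z\in\ker J$ that is not inner and a non-zero $E$-linear form $\lambda$ on $\g^s$ with $\lambda\circ J=0$. By Lemma~\ref{lem:cokernel}, there is an index $i_0$ such that the form $\omega(v)=\lambda_{i_0}([v,\xi_{i_0}])$ is non-zero.

Given a triple $\Delta=(e,h,f)$, an \emph{input map} for $\Delta$ is a map $\g^{s+1}\to\g$ of the form
\[
\iota(\delta,u)=2\delta+\sum_j\alpha_ju_j,\qquad\text{where }\alpha_j\in\Qp\text{ and }\sum_j\alpha_j\xi_j=h.
\]
Every triple has one, since the $\xi_j$ span $\g$. Lemma~\ref{lem:kernel} gives a triple $\Delta_1$ with an input map $\iota_1$ such that $P_{\Delta_1}\iota_1(z)\ne0$. Apply to this vector all the products of at most $n$ projections $P_\Delta$. By Lemma~\ref{lem:algebra}, the $E$-span of the results grows strictly with $n$ until it equals $\g$. Hence there are triples $\Delta_2,\ldots,\Delta_k$, with $1\le k\le d$, such that
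\begin{equation}\label{eq:chain}
\omega\big(P_k\cdots P_1\iota_1(z)\big)\ne0,\qquad\text{where }P_r=P_{\Delta_r}.
\end{equation}
Choose input maps $\iota_r$ for $\Delta_r$ when $2\le r\le k$, and $\iota_r'$ for the partners $\Delta_r'$ when $1\le r\le k$.

For $\kappa\in\Zp$, put
\[
K=-\sum_{r=1}^k(-\kappa)^{k-r}P_k\cdots P_r\,\iota_r:\ \g^{s+1}\longrightarrow\g.
\]
By \eqref{eq:chain}, $\omega(Kz)$ is a non-zero polynomial in $\kappa$. We fix $\kappa$ such that $\omega(Kz)\ne0$. Let $B:\g^{s+1}\to\g^s$ be the map whose $i_0$-th component is $2[K(\cdot),\xi_{i_0}]$ and whose other components vanish. Since $\lambda(Bz)\ne0$, the vector $Bz$ is not in the image of $J$.

Let $Jz_1,\ldots,Jz_n$ be an $E$-basis of this image. For all but finitely many $\epsilon\ne0$, the vectors $(J+\epsilon B)z_i$ and $Bz=\epsilon^{-1}(J+\epsilon B)z$ are linearly independent. We may therefore fix $\epsilon\in\Zp$ such that
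\begin{equation}\label{eq:drop}
\dim_E\ker(J+\epsilon B)<\dim_E\ker J.
\end{equation}

\emph{Step 2: the new system.}
We introduce $4k$ new indices $(r,0,\pm)$ and $(r,1,\pm)$, where $1\le r\le k$. We denote new indices by $\nu,\nu'$ and old ones by $i,j$, and we write $\sgn\nu$ for the last coordinate of $\nu$. To $(r,0,\pm)$ we attach the pair $(\Delta_r,\iota_r)$, and to $(r,1,\pm)$ the pair $(\Delta_r',\iota_r')$. We write $\Delta_\nu=(e_\nu,h_\nu,f_\nu)$ and $\iota_\nu$ for the objects attached to $\nu$, and $\alpha_{\nu j}$ for the coefficients of $\iota_\nu$.

Define a matrix $(n_{\nu\nu'})$ by
\[
n_{(r,0,\pm),(r,1,\pm)}=n_{(r,1,\pm),(r,0,\pm)}=1,\qquad n_{(r,0,\pm),(r-1,1,\pm)}=\kappa\quad(r\ge2),
\]
where the two signs in each entry agree. All the other entries are zero. Choose $\beta_{\nu j}\in\Qp$ such that
\[
\sum_j\beta_{\nu j}\xi_j=\sum_{\nu'}n_{\nu\nu'}(\sgn\nu')\,e_{\nu'},
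\]
and fix a non-zero $q\in\Zp$ such that all the $q\alpha_{\nu j}$ and $q\beta_{\nu j}$ lie in $\Zp$.

Let $t\in\Zp$ be non-zero and small enough that $te_\nu\in L$ for all $\nu$. We put
\[
\xi_\nu=(\sgn\nu)\,te_\nu,\qquad c_\nu=2q,\qquad a_{\nu j}=q(\alpha_{\nu j}-t\beta_{\nu j}),\qquad a_{\nu\nu'}=qn_{\nu\nu'}.
\]
We put $a_{i\nu}=\epsilon$ if $i=i_0$ and $\nu=(k,1,\pm)$, and $a_{i\nu}=0$ otherwise. By Corollary~\ref{cor:extend}, the matrix $b$ can be extended so that the new tuple is realizable and $b_{\nu j}=0$. The entries $b_{i\nu}$ and $b_{\nu\nu'}$ depend on $t$ in an unknown way, but they lie in $\Zp$.

Since $\xi_{(k,1,+)}+\xi_{(k,1,-)}=0$, the old elements $\eta_i$ are unchanged. Our choice of $\beta_{\nu j}$ gives $\eta_\nu=qh_\nu$. Hence (L1) and (L2) hold, and we have a linking system of size $s+4k$. Let $J'$ be its Jacobian.

\emph{Step 3: letting $t$ tend to zero.}
We write each new variable as $u_\nu=v_\nu+tv_\nu^\circ$, where $v_\nu\in\g_2(\Delta_\nu)$ and $v_\nu^\circ$ lies in the sum of the other eigenspaces of $\ad h_\nu$. We also divide the $\nu$-th component of $J'$ by $(\sgn\nu)qt$. These operations do not change the dimension of the kernel. By \eqref{eq:J}, the resulting map is $J^0+O(t)$, where
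\begin{align*}
J^0_i&=J_i(\delta,u)\qquad(i\ne i_0),\\
J^0_{i_0}&=J_{i_0}(\delta,u)+\epsilon\,[v_{(k,1,+)}+v_{(k,1,-)},\,\xi_{i_0}],\\
J^0_\nu&=\Big[\iota_\nu(\delta,u)+\sum_{\nu'}n_{\nu\nu'}v_{\nu'},\ e_\nu\Big]+(\sgn\nu)(\ad h_\nu-2)v_\nu^\circ.
\end{align*}
Here $u=(u_j)_j$ stands for the old variables. The map $J^0$ does not depend on $t$. The implied constant in $O(t)$ is independent of the unknown entries of $b$, because these are bounded and multiply $[\delta,\xi_\nu]=O(t)$. For sufficiently small $t$, we therefore have
\[
\dim_E\ker J'\le\dim_E\ker J^0.
\]

It remains to compute $\ker J^0$. In the equation $J^0_\nu=0$, the components of weight different from $2$ determine $v_\nu^\circ$ uniquely, and this variable occurs nowhere else. The components of weight $2$ give the following equations for either choice of sign, which we omit from the notation:
\[
\varphi_{\Delta_r}\big(\iota_r(\delta,u)+\kappa v_{(r-1,1)}+v_{(r,1)}\big)=0,\qquad\varphi_{\Delta_r'}\big(\iota_r'(\delta,u)+v_{(r,0)}\big)=0,
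\]
where $v_{(0,1)}=0$. By Lemma~\ref{lem:partner}, the second equation determines $v_{(r,0)}$ uniquely, and the first is equivalent to
\[
v_{(r,1)}=-P_r\big(\iota_r(\delta,u)+\kappa v_{(r-1,1)}\big).
\]
Thus $(\delta,u)$ determines all the new variables, and $v_{(k,1,\pm)}=K(\delta,u)$. The remaining equations say that $(J+\epsilon B)(\delta,u)=0$. Hence $\ker J^0\cong\ker(J+\epsilon B)$, and we conclude by \eqref{eq:drop}.
\end{proof}

\begin{corollary}\label{cor:surjective}
There is a linking system of size less than $2d^4$ whose Jacobian is surjective.
\end{corollary}
\begin{proof}
We start from the system of size $s_0=d(d-1)/2$ given by Lemma~\ref{lem:start}. For any linking system, the cokernel of $J$ has dimension $\dim_E\ker J-\dim_E\g$ over $E$. Initially, this is at most $s_0d$. After at most $s_0d$ applications of Proposition~\ref{prop:shrink}, the cokernel vanishes. The size is then at most $s_0(1+4d^2)<2d^4$.
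\end{proof}

\section{Semisimple extensions and their Iwasawa modules}

\subsection{Realizing semisimple Lie algebras}

\begin{theorem}\label{thm:main}
Let $\h$ be a semisimple Lie algebra of dimension $d$ over $\Qp$. The following are equivalent.
\begin{enumerate}[(i)]
\item Every simple factor of $\h$ is isotropic.
\item There is a Galois extension $F/\QQ$ whose Galois group is uniform with Lie algebra $\h$.
\item There is such an extension in which at most $2d^4$ primes ramify.
\end{enumerate}
If these hold and $m_0\ge1$ is given, the extension in (iii) may be chosen so that the primes other than $p$ that ramify in it are all congruent to $1$ modulo $p^{m_0}$. There is at least one such prime.
\end{theorem}
\begin{proof}
It is clear that (iii) implies (ii). Assume (ii), and suppose that $\g$ is an anisotropic factor of $\h$. Since $H=\Gal(F/\QQ)$ is uniform, $\Ad(g)=\exp(\ad\log g)$ for all $g\in H$. Let $\ell\ne p$ be a prime and let $\tau\in H$ generate an inertia group at $\ell$. As $\tau$ is conjugate to $\tau^\ell$, the operator $\ad\log\tau$ is conjugate to $\ell\ad\log\tau$, so it is nilpotent. The component of $\log\tau$ in $\g$ must vanish, which means that $\tau$ acts trivially on $\g$. The adjoint representation $H\to\Aut(\g)$ is thus unramified outside $p$. By Theorem~\ref{thm:koch} with $S=\emptyset$, its image is procyclic. This is absurd, because the image has Lie algebra $\g$. Hence (ii) implies (i).

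Now assume (i), and let $\g^{(1)},\ldots,\g^{(n)}$ be the simple factors of $\h$. We apply Corollary~\ref{cor:surjective} and Proposition~\ref{prop:hensel} to each factor in turn. This gives integers $k_j$, marked sets $S_j$ of level $m_j$ and representations
\[
\rho_j:G_{S_j}\longrightarrow U^{(j)}_{m_j-k_j},
\]
where $U^{(j)}_\bullet$ denotes the filtration attached to $\g^{(j)}$ in \S\ref{S:hensel}. We choose $m_j>\max(m_0,3k_j)$ so large that $p^{m_j}$ exceeds all the primes of $S_1,\ldots,S_{j-1}$. The sets $S_j$ are then pairwise disjoint.

Let $H$ be the image of $\cG$ under $(\rho_1,\ldots,\rho_n)$, and $F$ the corresponding extension of $\QQ$. An inertia group at a prime of $S_j$ is killed by $\rho_i$ for $i\ne j$. Therefore,
\begin{equation}\label{eq:sandwich}
\prod_jU^{(j)}_{m_j+k_j}\ \subset\ H\ \subset\ \prod_jU^{(j)}_{m_j-k_j}.
\end{equation}
In particular, $H$ is finitely generated and torsion-free, with Lie algebra $\h$. Since $2(m_j-k_j)\ge m_j+k_j+1$, we deduce from \eqref{eq:BCH} that
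\[
[H,H]\subset\prod_jU^{(j)}_{2(m_j-k_j)}\subset\prod_jU^{(j)}_{m_j+k_j+1}\subset H^p.
\]
Thus $H$ is uniform. The extension $F/\QQ$ is unramified outside $p$ and the sets $S_j$, and $1+\sum_j\#S_j\le2d^4$. It is ramified at some prime of $S_1$ by Proposition~\ref{prop:hensel}. This proves (iii) and the last assertions.
\end{proof}

\begin{corollary}\label{cor:reps}
Let $\mathbf{H}$ be a semisimple algebraic group over $\Qp$ whose Lie algebra has no anisotropic factor. Every neighbourhood of $1$ in $\mathbf{H}(\Qp)$ contains an open subgroup that is the image of a finitely ramified continuous representation of $\Gal(\overline{\QQ}/\QQ)$.
\end{corollary}
\begin{proof}
If the $m_j$ are large enough, the exponential map identifies the right-hand side of \eqref{eq:sandwich} with an open subgroup of $\mathbf{H}(\Qp)$ inside the given neighbourhood.
\end{proof}

\subsection{Failure of pseudo-nullity}
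We recall the theorem of Hachimori and Sharifi. Let $K_\infty/K$ be a finitely ramified Galois extension of CM fields, where $K$ is a number field containing $\mu_p$ and $K_\infty$ contains $K^{\mathrm{c}}=K(\mu_{p^\infty})$. Suppose that $G=\Gal(K_\infty/K)$ is a torsion-free pro-$p$ Lie group of dimension at least two, and put $H'=\Gal(K_\infty/K^{\mathrm{c}})$. Let $\X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $K_\infty$. Let $\X^-$ be its direct summand on which complex conjugation acts as $-1$. We write $\mu^-$ and $\lambda^-$ for the Iwasawa invariants of the minus part for $K^{\mathrm{c}}/K$. Finally, let $Q$ be the set of primes of the maximal real subfield of $K^{\mathrm{c}}$ that do not divide $p$, split in $K^{\mathrm{c}}$ and ramify in $K_\infty$.

\begin{theorem}\label{thm:HS}
If $\mu^-=0$, then $\X^-$ is finitely generated over $\Lambda(H')$ and
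\[
\rank_{\Lambda(H')}\X^-=\lambda^--1+\#Q.
\]
If this number is positive, then $\X$ is not pseudo-null over $\Lambda(G)$.
\end{theorem}
\begin{proof}
The formula is \cite[Theorem~1.2]{HS}. The last assertion is deduced there from a result of Venjakob \cite{venjakob}: a $\Lambda(G)$-module that is finitely generated over $\Lambda(H')$ is pseudo-null if and only if it is $\Lambda(H')$-torsion.
\end{proof}

\begin{corollary}\label{cor:pseudonull}
Let $\h$ be a semisimple Lie algebra over $\Qp$ with no anisotropic factor and let $r\ge1$. There is an extension $K_\infty$ of $K=\QQ(\mu_p)$ as above such that $G$ has Lie algebra $\h\oplus\Qp$ and $\X^-$ is finitely generated of rank at least $r$ over $\Lambda(H')$. In particular, $\X$ is not pseudo-null.
\end{corollary}
\begin{proof}
Choose $m_0$ such that $p^{m_0-1}>r$, and let $F$ be the extension given by Theorem~\ref{thm:main}. It is totally real, so $K_\infty=F(\mu_{p^\infty})$ is a CM field. The group $H=\Gal(F/\QQ)$ has finite abelianization because $\h$ is semisimple. Hence $G$ is an open subgroup of $H\times\Zp$. In particular, it is torsion-free and pro-$p$, with Lie algebra $\h\oplus\Qp$.

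We have $\mu^-=0$ by the theorem of Ferrero and Washington \cite{FW}. Let $\ell\equiv1\pmod{p^{m_0}}$ be a prime that ramifies in $F$. It is unramified in $K^{\mathrm{c}}$ and splits completely in $\QQ(\mu_{p^{m_0}})$. It therefore contributes at least $p^{m_0-1}(p-1)/2\ge r+1$ primes to $Q$. The corollary now follows from Theorem~\ref{thm:HS}.
\end{proof}

\end{document}
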